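\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumption}{Assumption}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\out}{{\mathrm{out}}}

\begin{document}
\title[Superpositions of finite smoothness]{Hilbert's thirteenth problem for superpositions of finite smoothness in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a linear functional equation along finitely many foliations, with $C^1$-coefficients and a measurable solution, has a $C^1$-solution outside a set of small measure, under a generic rank assumption. We apply this to the smooth form of Hilbert's thirteenth problem: for every $n\ge3$ there is an entire function of $n$ variables which is on no open set a finite superposition of $C^{n-1}$-functions of fewer variables.
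\end{abstract}
\maketitle

\section{Introduction}

Fix $n\ge3$ and $0\le k\le\infty$. A function $F$ on an open set $\Omega\subset\R^n$ is a \emph{$C^k$-superposition} if there are functions $v_1,\dots,v_{n+d}$ on $\Omega$ such that:
\begin{enumerate}
\item $v_1,\dots,v_n$ are the coordinates;
\item $v_{n+i}=g_i\circ u_i$, where $u_i$ is an $(n-1)$-tuple of earlier $v$'s and $g_i$ is $C^k$ on an open set containing $u_i(\Omega)$;
\item $F=v_{n+d}$.
\end{enumerate}
The number $d$ and the depth of nesting are arbitrary.

When posing his thirteenth problem, Hilbert \cite{Hil} observed that some analytic functions are not superpositions. His argument counts derivatives up to an order which grows with $d$, so it needs $k=\infty$. The question is whether a finite $k$ is enough. Kolmogorov conjectured that even $k=1$ is; see \cite{VH,Vit04} for the history. We know of no published proof for any finite $k$ in any dimension.

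We answer the question in every dimension, with $k=n-1$: \emph{an analytic $C^{n-1}$-superposition satisfies an algebraic differential equation, and so most entire functions are nowhere $C^{n-1}$-superpositions} (Theorems~\ref{pde} and~\ref{main}). We do not reach Kolmogorov's value $k=1$.

The starting point is the averaging method of Montgomery and Zippin \cite{MZ}, as used for local semiflows by Filipovi\'c and Teichmann \cite{FT}. One integrates a functional equation over an auxiliary variable, inverts the averaged coefficient, and finds that the solution is differentiable. We use this to supply the derivatives missing from Hilbert's argument, one at a time. Two difficulties arise. Our equations have many nondifferentiable solutions, so a good one has to be selected. Moreover, the averaged coefficients may degenerate, so we have to work on sets with holes.

For comparison we recall what is classical.

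\begin{theorem}\label{classical}\
\begin{enumerate}
\item {\rm(Arnold \cite{Arn}, Kolmogorov \cite{Kol})} Every continuous function on a closed cube is a $C^0$-superposition.
\item {\rm(Vitushkin, see \cite{Vit04})} If $1\le k<\infty$ and $1\le p<kn/(n-1)$, some $C^p$-function is not a $C^k$-superposition.
\item {\rm(Hilbert \cite{Hil}, Ostrowski \cite{Ost}; see also \cite{FKF})} Every $C^\infty$-superposition satisfies a nontrivial algebraic differential equation over $\Q$.
\end{enumerate}
\end{theorem}

\begin{example}\label{ex}
Let $p_\beta$, $\beta\in\mathbb N_0^n$, be distinct primes and put
\[F(x)=\sum_\beta e^{-\sqrt{p_\beta}}\,x^\beta/\beta!\,.\]
This function is entire. By the Lindemann--Weierstrass theorem its derivatives at $0$ are algebraically independent over $\Q$, so it is not a $C^\infty$-superposition. Theorem~\ref{classical} says nothing about it for $1\le k<\infty$.
\end{example}

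The closest earlier results for analytic $F$ concern \emph{linear} superpositions $\sum p_j\cdot f_j\circ u_j$ in which $p_j$ and $u_j$ are fixed before $F$ is chosen. They are due to Vitushkin and Henkin \cite{Vit64,VH} and, in three variables, to Fridman \cite{Fri}. Averaging is also a basic tool in the regularity theory of functional equations \cite{Jar}, where the hypotheses force every solution to be regular.

Section~\ref{secreg} contains the regularity theorem and Section~\ref{secappl} its application. Two geometric lemmas are proved in the appendix. We close the introduction with a normal form.

\begin{lemma}\label{normal}
Let $F$ be a $C^{n-1}$-superposition. After shrinking $\Omega$ we may assume that all $u_i$ are submersions and that $g_i\in C^{n-1}(\R^{n-1})$. Let $\mathcal R_i$ be the $\Q$-algebra generated by the functions $a\circ u_j$ with $j\le i$ and $a\in C^1(\R^{n-1})$. Then $\ker du_i$ is spanned by a vector field $\xi_i$ with components in $\mathcal R_{i-1}$.
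\end{lemma}
\begin{proof}
Shrink $\Omega$ until $u_i$ has constant rank. Locally $v_{n+i}$ is then a $C^{n-1}$-function of independent components of $u_i$. Complete these by coordinates to a submersion, and cut off the new $g_i$. By the chain rule, $\nabla v_{n+j}$ has components in $\mathcal R_j$. Take for $\xi_i$ the cross product of the rows of $du_i$.
\end{proof}

\section{Averaging along several foliations}\label{secreg}

Let $u_j$, $j\in J=\{1,\dots,d\}$, be $C^{n-1}$-submersions from a neighborhood of $0\in\R^n$ to $\R^{n-1}$. Complete $u_j$ to a chart by a linear form, and let $Y_j$ be the last coordinate field of this chart. It is of class $C^{n-2}$ and has a $C^{n-1}$-flow. For $\emptyset\ne S\subset J$ and $r\le n-1$, let $D_S^r$ be spanned by the brackets $[Y_{j_1},[Y_{j_2},\dots]]$ of length at most $r$ with indices in $S$. These brackets are continuous. Put $D_S=D_S^{n-1}$.

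\begin{assumption}
All $D_S^r$ have constant rank near $0$.
\end{assumption}

Since ranks are lower semicontinuous, this can be achieved by an arbitrarily small shift of the origin.

\begin{lemma}\label{charts}
Near $0$ there are $C^{n-1}$-charts $(w_S,r_S)$ with $D_S=\ker dw_S$.
\end{lemma}

If $D_S$ has rank $n$, then $w_S$ is constant. Call $S$ \emph{closed} if it contains every $j$ for which $Y_j$ is tangent to $D_S$. Every $S$ \emph{generates} a smallest closed set containing it, which has the same distribution. We write $[j]$ for the set generated by $\{j\}$. From now on $S,T$ denote closed sets.

Let $V$ be a small ball about $0$ and $U$ the ball of twice the radius. On $U$, the map $w_T$ is a function of $w_S$ if $S\subset T$, and $w_{[j]}$ and $u_j$ are functions of each other. An \emph{$S$-leaf} is a level set of $w_S$ in $V$. It carries Lebesgue measure $\lambda$ in the variable $r_S$. Let $\Phi_S^y$ be the map which fixes $w_S$ and adds $y$ to $r_S$. Let $\Lambda\ge1$ be a Lipschitz constant for the $\Phi^y_S$, the $u_j$ and the inverses of the charts $(u_j,r_{[j]})$. We use maximum norms for vectors, and $\|f\|_Z=\sup_Z|f|$.

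\subsection*{Chain operators}
A \emph{word} is a sequence $\alpha=(S_1,\dots,S_q)$, $q\ge0$. Given $z$ and $y=(y_1,\dots,y_q)$, put $z_0=z$ and $z_i=\Phi_{S_i}^{y_i}(z_{i-1})$. Define
\[A_\alpha f(z)=\int_{z_1,\dots,z_q\in V}f(z_q)\,dy .\]
Thus $A_S$ integrates over $S$-leaves. A \emph{chain operator} is a finite sum
\[Af(z)=\sum_\alpha\int a_\alpha(z,y)f(z_q)\,dy,\qquad z\in V,\]
with matrix-valued $C^1$-kernels compactly supported in $\{z\in U,\ z_1,\dots,z_q\in V\}$. The empty word gives multiplication operators, and products correspond to concatenation of words.

We call $\alpha$ \emph{$T$-mixing} if it is a concatenation of $N=n^22^{2^d}$ words, in each of which the union of the letters generates $T$. We take $V$ so small that the next lemma holds.

\begin{lemma}\label{mix}
Let all letters of $\alpha$ be subsets of $T$, let $A$ be a chain operator with the single word $\alpha$, and let $\epsilon>0$.
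\begin{enumerate}
\item If $T$ is a letter of $\alpha$, then $A$ can be written with the word $(T)$. The passage to the new kernel is linear, bounded for the sup norm, and contractive in $L^1(dy)$ for each $z$.
\item If $\alpha$ is $T$-mixing, then $A$ is a chain operator with the word $(T)$ plus one with letters in $T$ and mass less than $\epsilon$ on $V$.
\item If $\alpha$ is $T$-mixing, there is $C$ with $A_\alpha f\le CA_Tf+\epsilon\|f\|_V$ for all Borel $f\ge0$.
\end{enumerate}
\end{lemma}

Here ``letters in $T$'' means that all letters are subsets of $T$, and the \emph{mass} on $Z\subset V$ of an operator with given kernels is
\[|A|_Z=\sup_{z\in Z}\sum_\alpha\Lambda^{|\alpha|}\int|a_\alpha(z,y)|\,dy .\]
Restricting the integrals to $z_q\notin Z$ defines $|A|_Z^\out$. For $0\le\delta\le1$ put
\[[f]_{\delta,Z}=\sup_{z\ne z'\in Z}\frac{|f(z)-f(z')|}{\delta+|z-z'|}.\]
Compare the chains which start at nearby points $z,z'$ with the same $y$. Their kernels differ by $O(|z-z'|)$ and their endpoints by at most $\Lambda^{|\alpha|}|z-z'|$. Hence
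\begin{equation}\label{two}
\begin{aligned}
{}[Af]_{\delta,Z}&\le|A|_Z[f]_{\delta,V}+C\|f\|_V,\\
[Af]_{\delta,Z}&\le2|A|_Z^\out[f]_{\delta,V}+C\|f\|_V\quad\text{if }f|_Z=0,
\end{aligned}
\end{equation}
with $C$ independent of $\delta$ and $f$. These are two-norm inequalities in the style of \cite{ITM}.

\subsection*{Sets with holes}
A Borel set $B\subset V$ is \emph{$\theta$-thin} if every leaf, of every type, either lies in $B$ or meets $B$ in measure at most $\theta$. A union of $\theta_i$-thin sets is $\sum\theta_i$-thin. Considering the first entrance of a chain into $B$ gives $A_\alpha1_B\le C_\alpha\theta$ outside $B$. In particular
\begin{equation}\label{leak}
|A|^\out_{Z\setminus B}\le|A|^\out_Z+C_A\theta .
\end{equation}

\begin{lemma}\label{thin}
For $\theta>0$, every Borel set $B\subset V$ lies in a smallest $\theta$-thin set $B^*$, and $|B^*|\le C_\theta|B|$.
\end{lemma}
\begin{proof}
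Fix $T$ and let $B_0=B$. Obtain $B_k$ from $B_{k-1}$ by adding all $S$-leaves, $S\subset T$, which meet $B_{k-1}$ in measure greater than $\theta$. Put $c_T(B)=\bigcup B_k$, so that $B^*=c_J(B)$. We show by induction on $T$ that
\[1_{c_T(B)}\le M_T1_B,\]
where $M_T$ is a finite positive combination of operators $A_\alpha$ with letters in $T$, independent of $B$. This suffices, since such operators are bounded on $L^1(V)$. They are also uniformly bounded on $L^1$ of the $T$-leaves.

For minimal $T$ take $M_T=I+\theta^{-1}A_T$. Otherwise let $S_0\subsetneq T$, and let $B'$ be the union of $B$ and the leaves of types $S\not\subset S_0$ added up to stage $k$. Then $B_k\subset c_{S_0}(B')$, so
\[1_{B_{k-1}}\le1_{B_k}\le M_{S_0}\Bigl(1_B+\theta^{-1}\sum_{S\subset T,\ S\not\subset S_0}A_S1_{B_{k-1}}\Bigr).\]
Substitute these inequalities into one another, running $N$ times through all $S_0$. Every word then applied to $1_{B_{k-1}}$ is $T$-mixing. Lemma~\ref{mix}(3) gives
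\[1_{B_k}\le M1_B+CA_T1_{B_{k-1}}+\tfrac13 ,\]
with $M$ of the required form, and $M,C$ independent of $k$ and $B$.

Consider a $T$-leaf $\ell$ with $\lambda(B\cap\ell)\le\eta$. If $\lambda(B_{k-1}\cap\ell)\le1/(3C)$, then $1_{B_k}\le3M1_B$ on $\ell$, and so $\lambda(B_k\cap\ell)\le C'\eta$. For a small fixed $\eta$ this applies to all $k$ by induction. On the other leaves $1\le\eta^{-1}A_T1_B$. Take $M_T=3M+\eta^{-1}A_T$.
\end{proof}

For compact $Z\subset V$ choose $\chi_\nu\in C^1_c(V)$ with $1_Z\le\chi_\nu\le1$, supported within distance $1/\nu$ of $Z$. Call $Z$ \emph{regular} if
\begin{description}
\item[(R1)] $A_\alpha(\chi_\nu-1_Z)\to0$ uniformly on $Z$, for every word $\alpha$;
\item[(R2)] for each $\rho>0$, the measures $\lambda\{z'\in Z\cap\ell:|z'-z|<\rho\}$ have a positive lower bound over all leaves $\ell$ and all $z\in Z\cap\ell$.
\end{description}

\begin{lemma}\label{lusin}
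Let $Z_0\subset V$ be Borel and $\theta>0$, and let finitely many Borel functions be given. There is a $\theta$-thin set $B$ with $|B|\le\theta$ such that $Z=Z_0\setminus B$ is compact and regular, and the functions are continuous on $Z$.
\end{lemma}
\begin{proof}
We construct sets $Z_0\supset K_1\supset Z_1\supset K_2\supset\cdots$ and numbers $c_k>0$. At step $k$ put $\theta_k=2^{-k}\min(\theta,c_1,\dots,c_{k-1})$, and let $*$ refer to $\theta_k$.

By the theorems of Lusin and Egorov there is a compact $K_k\subset Z_{k-1}$, of nearly full measure, with two properties. The given functions are continuous on $K_k$. If $k\ge2$ and $O_m$ is the $1/m$-neighborhood of $K_{k-1}$, then $A_\alpha1_{O_m\setminus K_{k-1}}\to0$ uniformly on $K_k$ for $|\alpha|\le k$.

Partition $\R^n$ into cubes $Q$ of side $1/k$. Start with $B^0=Z_{k-1}\setminus K_k$. Obtain $B^{i+1}$ by adding to $B^i$ all sets $(Z_{k-1}\setminus(B^i)^*)\cap\ell\cap Q$ of $\lambda$-measure less than $2c_k$. Each pair $(\ell,Q)$ contributes at most once, so $|\bigcup B^i|\le|B^0|+C(k)c_k$. By Lemma~\ref{thin} we can choose $K_k$ and $c_k$ so that the $\theta_k$-thin set $B_k=\bigcup_i(B^i)^*$ has measure at most $\theta_k$. Put $Z_k=Z_{k-1}\setminus B_k$. Every nonempty set $Z_k\cap\ell\cap Q$ has measure at least $2c_k$.

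Let $B=\bigcup B_k$. Then $Z=\bigcap K_k$ is compact. A leaf meeting $Z$ loses at most $c_k$ after step $k$, which gives (R2). On $Z$ we have $A_\alpha1_{K_{k-1}\setminus Z}\le C_\alpha\sum_{i\ge k-1}\theta_i$. Together with the choice of $K_k$ this gives (R1).
\end{proof}

To \emph{refine} $Z$ means to pass to a regular set $Z\setminus B$, where $B$ is $\theta$-thin, $|B|\le\theta$, and $\theta$ is as small as we wish.

\subsection*{The equation}
Let $p_j:U\to\R^{m_j}$ be $C^1$, normalized by $\sum_j\|p_j(z)\|_{\ell^1}\le1$ on $V$. Let $X_S$ be the space of tuples $h=(h_j)_{j\in S}$, where $h_j:V\to\R^{m_j}$ is a bounded Borel function of $u_j$. We regard $X_S$ as a subspace of $X_T$ for $S\subset T$, and put
\[Lh=\sum_jp_j\cdot h_j .\]
For compact $Z$, let $C_S(Z)$ consist of the tuples of continuous functions of the $u_j$ on $Z$. A \emph{null solution} on $Z$ is a tuple with $Lh=0$ on $Z$.

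If $Z$ is regular, every $h\in C_S(Z)$ has, for each $\delta$, a continuous extension in $X_S$ with the same sup norm and
\begin{equation}\label{ext}
[h]_{\delta,V}\le\Lambda^2[h]_{\delta,Z}+C\|h\|_Z .
\end{equation}
Indeed, by (R1) and (R2), sufficiently close fibers of $u_j$ which meet $Z$ contain points of $Z$ with the same coordinate $r_{[j]}$. So the seminorm of $h_j$ on $u_j(Z)$ is at most $M=\Lambda[h]_{\delta,Z}+C\|h\|_Z$. Each scalar component differs from its greatest $M$-Lipschitz minorant by a continuous function with values in $[0,M\delta]$. Extend both parts and truncate.

A \emph{gauge operator} on $X_T$ is a finite sum $\Gamma h=\sum v\,Bh$ of the following terms: for some $S\subset T$, $v\in X_S$ is a $C^1$ null solution on $Z$, and $B$ is a chain operator whose values are scalar functions of $w_S$. Thus $\Gamma h\in X_T$ and $L\Gamma h=0$ on $Z$. \emph{All operators used in connection with $X_T$ have letters in $T$.} The symbol $G$ always denotes an operator from scalar functions to $X_T$.

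We say that $Z$ is \emph{$T$-good} if there are a gauge operator $\Gamma$ and chain operators $G,E$ with
\begin{equation}\label{good}
I=\Gamma+GL+E\ \text{ on }X_T,\qquad|E|_Z+|G|_Z^\out<1/(2\Lambda).
\end{equation}
By \eqref{leak} this property survives refinement. We shall obtain it by induction on $T$.

We need a calculus for averages over a regular set $Z$. A sequence $A=(A_\nu)$ of chain operators on a given space of functions is a \emph{$Z$-operator} if it can be written as follows: the words come from a fixed finite set, and the kernels are uniformly bounded and converge in $L^1(dy)$, uniformly in $z\in Z$, to kernels vanishing for $z_q\notin Z$. In particular $|A_\nu|_Z^\out\to0$. Let $\|A\|_*$ be the infimum of $\lim|A_\nu|_Z$ over all such representations.

Products of $Z$-operators are $Z$-operators, and $\|AB\|_*\le\|A\|_*\|B\|_*$, because in the limit $A$ uses only values on $Z$. We identify $A$ and $B$ if $\|A-B\|_*=0$. The limit of a $Z$-operator from $X_T$ to $X_T$ acts on $C_T(Z\cap\ell)$ for every $T$-leaf $\ell$, with norm at most $\|A\|_*$. Multiplication by an element of $C_T(Z)$ is a $Z$-operator, by $C^1$-approximation.

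By (R2), $A_{[j]}1_Z\ge c>0$ on $Z$. Choose a bounded $C^1$-function $\phi\ge0$ with $x\phi(x)\le1$, and equality for $x\ge c$. Put
\[(\Pi_\nu f)_j=\phi(A_{[j]}\chi_\nu)\,A_{[j]}(\chi_\nu f_j).\]
This maps arbitrary tuples into $X_T$ and has mass at most $\Lambda$ on $V$. By (R1), $A\chi=(A\chi_\nu)$ and $A\Pi=(A\Pi_\nu)$ are $Z$-operators for every chain operator $A$. On $X_T$, the operator $\Pi_\nu$ multiplies by functions equal to $1$ on $Z$. Hence $\Pi=I$ there.

\begin{lemma}\label{row}
Let $D$ be a $Z$-operator on $X_T$ each of whose words contains the letter $T$. For $z\in Z$ on the $T$-leaf $\ell$, let $\|D(z)\|$ be the norm of $h\mapsto Dh(z)$ on $C_T(Z\cap\ell)$. Then $\|D(z)\|$ is continuous on $Z$, and
\[\|D\|_*\le\Lambda\Bigl(\sum m_j\Bigr)\max_Z\|D(z)\|.\]
\end{lemma}
\begin{proof}
Write $D=D\Pi$ with the word $(T)$, by Lemma~\ref{mix}(1). The limit kernel depends continuously on $z\in Z$ as an element of $L^1$. Each entry acting on $h_j$ has constant sign along the fibers of $u_j$ in $Z$. Hence the $L^1$-norm of a row equals its norm as a functional on $C_T(Z\cap\ell)$.
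\end{proof}

For $Z$-operators on $X_T$ write $A\sim I$ if $A=I-\Gamma-GL$, where $G$ and the factors $B$ in the gauge operator $\Gamma$ are now $Z$-operators. Then $LA=(I-LG)L$. It follows that products of operators $\sim I$ are $\sim I$. So are their linear combinations with coefficients which are $C^1$-functions of $w_T$ with sum $1$ on $Z$.

\subsection*{The induction step}
In the next four lemmas $T$ is fixed, and $Z$ is regular and $S$-good for all $S\subsetneq T$. First we reduce the identity to an average over $T$-leaves.

\begin{lemma}\label{sweep}
There are a gauge operator $\Gamma$ and chain operators $G,K,E$, where $K$ has the word $(T)$, such that
\begin{equation}\label{par}
I=\Gamma+GL+K+E\ \text{ on }X_T,\qquad|E|_Z+|G|_Z^\out<1/(6\Lambda^2).
\end{equation}
\end{lemma}
\begin{proof}
For $S\subsetneq T$ take $\Gamma_S,G_S,E_S$ from \eqref{good}, and let $P_S:X_T\to X_S$ be the coordinate projection. Put
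\[R_S=(I-\Gamma_SP_S-G_S\chi L)\Pi\sim I .\]
This operator does not change the components outside $S$. On $X_S$ it equals $(E_S+G_S(1-\chi)L)\Pi$, which has norm at most $1/2$. By this triangular form the powers $R_S^k$ are bounded and $\|R_S^kP_S\|_*\le2^{-k}$. Consequently
\[R=\Bigl(\Pi\prod_{S\subsetneq T}R_S^k\Bigr)^N\quad\text{and}\quad R'=\Bigl(\Pi\prod_{S\subsetneq T}R_S^k\,\Pi(I-P_S)\Bigr)^N\]
satisfy $R\sim I$ and $\|R-R'\|_*\to0$ as $k\to\infty$.

The words of $\Pi(I-P_S)$ are the $([j])$ with $j\notin S$. So each word of the expression in the second parenthesis is nonempty and has, for every $S\subsetneq T$, a letter not contained in $S$. Thus all words of $R'$ are $T$-mixing. Fix a large $k$, then a large $\nu$, and apply Lemma~\ref{mix}(2) to $R'_\nu$.
\end{proof}

We fix \eqref{par}, which survives refinement. Removing points from $Z$ can create new null solutions. The next lemma shows that this process can be stopped.

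\begin{lemma}\label{stable}
After refining $Z$, the following holds for every $T$-leaf $\ell$: each null solution in $C_T(Z\cap\ell)$ extends to a null solution in $C_T(Z)$.
\end{lemma}
\begin{proof}
The functions $K\varphi$ with $|\varphi|\le1$ are uniformly bounded and uniformly Lipschitz along $T$-leaves. So there is $\kappa$ such that no leaf carries more than $\kappa$ of them at mutual distances greater than $1/6$. Fix a small $\theta$, to which $*$ refers, and then $\theta'\ll\theta$.

We construct Borel sets $\emptyset=B^0\subset B^1\subset\cdots$ and, for each $T$-leaf, a list of tuples, initially empty. Put $Z_i=Z\setminus(B^i)^*$. At stage $i$ call $\varphi\in X_T|_\ell$ \emph{new} if $|\varphi|\le1$,
\[\lambda(Z_i\cap\ell\cap\{L\varphi\ne0\})\le\theta',\]
and $\|K\varphi-K\varphi'\|_\ell>1/6$ for all $\varphi'$ in the list of $\ell$. These are Borel conditions on the leaf parameter and on $\varphi\in L^1(dr_T)$.

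By the Jankov--von Neumann theorem \cite[18.1]{Kec}, a Borel subset of a product of Polish spaces has a universally measurable section over its projection. So we can select, in a Borel way, a new $\varphi$ on every leaf that has one, except for a Borel null set of leaves. Add $\varphi$ to the list. Obtain $B^{i+1}$ by adding to $B^i$ the exceptional leaves and the sets $Z_i\cap\ell\cap\{L\varphi\ne0\}$.

Each list receives at most $\kappa$ entries. Hence $|\bigcup B^i|\le C\kappa\theta'$, and the $\theta$-thin set $\bigcup(B^i)^*$ has measure at most $\theta$ for small $\theta'$. Let $\varphi_a\in X_T$, $a\le\kappa$, equal on each leaf the $a$-th entry of its list, or $0$ if there is none. These are null solutions on $\bigcap Z_i$. Apply Lemma~\ref{lusin} to this set, with parameter $\theta'/2$. We obtain a refinement $Z'$ of $Z$ on which all $\varphi_a-\Gamma\varphi_a$ are continuous.

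Let $\ell$ meet $Z'$, and let $\psi\in C_T(Z'\cap\ell)$ be a null solution with $|\psi|\le1$. Extend it to a continuous element of $X_T$ with the same bound. For large $i$ the list of $\ell$ no longer changes and $\lambda((Z_i\setminus Z')\cap\ell)\le\theta'$. Since $\psi$ is not new, $\|K\psi-K\varphi_a\|_\ell\le1/6$ for some $a$. Applying \eqref{par} to $\psi$ and to $\varphi_a$ gives
\[|\psi-(\Gamma\psi+\varphi_a-\Gamma\varphi_a)|\le\tfrac12\quad\text{on }Z'\cap\ell .\]
The expression in parentheses is a null solution in $C_T(Z')$, bounded independently of $\psi$. Repeat with twice the remainder, and sum the resulting geometric series.
\end{proof}

We keep this refinement. Now $K$ can be absorbed, at first with null solutions that are only continuous.

\begin{lemma}\label{riesz}
Let $\epsilon>0$. There are null solutions $\psi_1,\dots,\psi_m\in C_T(Z)$, chain operators $B_1,\dots,B_m$ whose values are scalar functions of $w_T$, a gauge operator $\Gamma$ and a chain operator $G$, such that
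\begin{equation}\label{hom}
I=\Gamma+\sum_{a=1}^mf_aB_a+GL+E\ \text{ on }X_T,\qquad|E|_Z+|G|^\out_Z<\epsilon,
\end{equation}
whenever the $f_a\in X_T$ are $C^1$ and sufficiently close to the $\psi_a$ on $Z$. Only $E$ depends on the $f_a$.
\end{lemma}
\begin{proof}
With the operators of \eqref{par} put $R=(I-\Gamma-G\chi L)\Pi\sim I$. Then
\[R=\Pi R=\Pi K\Pi+E_0,\qquad\|E_0\|_*\le\tfrac12 .\]
Fix a $T$-leaf $\ell$ meeting $Z$. On $C_T(Z\cap\ell)$ the operator $\Pi K\Pi$ is compact. So the spectrum of $R$ outside the disc of radius $3/4$ consists of finitely many eigenvalues of finite algebraic multiplicity. Let $P$ be the spectral projection at $1$, possibly zero. Let $q$ be a real polynomial with $q(1)=1$ such that $q(R)$ annihilates the root spaces of the other such eigenvalues. Then
\[Q=R^kq(R)\sim I,\qquad(I-P)Q\to0\ \text{ in norm on }C_T(Z\cap\ell)\ \text{ as }k\to\infty .\]
Moreover $Q=Q'+Q''$, where $Q''=E_0^kq(E_0)$ tends to $0$ in $\|\cdot\|_*$ and every word of $Q'$ contains $T$.

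Choose $e_i\in\operatorname{ran}P$ such that the $Le_i$ form a basis of $L(\operatorname{ran}P)$. By (R2) there are $b_i\in C^1_c(V)$ with $\int_{Z\cap\ell}b_iLe_{i'}\,d\lambda=\delta_{ii'}$. Extend the $e_i$ to elements of $C_T(Z)$ and put $G_0f=\sum e_iA_T(b_i\chi f)$. This $Z$-operator does not depend on $k$. The range of $(I-G_0L)P$ is finite-dimensional and consists of null solutions on $Z\cap\ell$. By Lemma~\ref{stable},
\[(I-G_0L)P=\sum_a\psi_a\otimes\mu_a,\]
with null solutions $\psi_a\in C_T(Z)$ and bounded functionals $\mu_a$ on $C_T(Z\cap\ell)$.

By Lemma~\ref{mix}(1), $\mu_a\circ Q'$ is integration against an $L^1$-density on $Z\cap\ell$. Approximate this density by a $C^1$-function $\beta_a$, and put $B_ah=A_T(\chi\,\beta_a\cdot h)$. We have $(I-P)Q'\to0$ on $C_T(Z\cap\ell)$. So, given $\epsilon'>0$, we can choose $k$ and then the $\beta_a$ such that
\[D=(I-G_0L)Q'-\sum\psi_aB_a\]
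satisfies $\|D(z)\|<\epsilon'$ on $Z\cap\ell$, while $\|(I-G_0L)Q''\|_*<\epsilon'$. By Lemma~\ref{row} the first inequality persists on nearby leaves. Furthermore
\[\sum\psi_aB_a+D+(I-G_0L)Q''=(I-G_0L)Q\sim I .\]

Combine finitely many of these relations by a partition of unity on the compact set $w_T(Z)$, and apply Lemma~\ref{row} to the combination of the operators $D$. We obtain an identity $I=\Gamma+\sum\psi_aB_a+GL+E$ of $Z$-operators with
\[\|E\|_*\le\Bigl(1+\Lambda\sum m_j\Bigr)\epsilon' .\]
Take $\epsilon'$ small and pass to the $\nu$-th terms for large $\nu$. Replacing the approximants $\psi_{a,\nu}$ by $f_a$ changes $E$ by $\sum(\psi_{a,\nu}-f_a)B_{a,\nu}$, which has small mass on $Z$.
\end{proof}

We can now gain a derivative.

\begin{lemma}\label{gain}
Let $\psi_0\in C_T(Z)$ and $g\in C^1(U)$ satisfy $L\psi_0=g$ on $Z$. After a further refinement, $Z$ is $T$-good and $Lv_0=g$ on $Z$ for some $v_0\in X_T$ of class $C^1$.
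\end{lemma}
\begin{proof}
Use Lemma~\ref{riesz} with $\epsilon=1/(12\Lambda^2)$. For small $\eta$ choose $f_l\in X_T$ of class $C^1$ with $\|f_l-\psi_l\|_Z\le\eta$, $0\le l\le m$. Fix $\delta\in(0,1]$. Below, no constant depends on $\delta$, and only $C_\eta$ depends on $\eta$ and the $f_l$.

Suppose that $v_l\in C_T(Z)$ and $Lv_l=L\psi_l$ on $Z$ for $0\le l\le m$. Extend $r_l=v_l-f_l$ to $V$ by \eqref{ext}, and put
\[v_l'=v_l-\Gamma r_l-\sum_{a=1}^mv_aB_ar_l\quad\text{on }Z .\]
Then again $Lv_l'=L\psi_l$ on $Z$. By \eqref{hom},
\[r_l':=v_l'-f_l=GLr_l+Er_l-\sum_{a=1}^mr_aB_ar_l\quad\text{on }Z .\]
On $Z$ the function $Lr_l=L\psi_l-Lf_l$ is bounded by $\eta$ and agrees with a fixed $C^1$-function $e_l$. Let $x=\max\|r_l\|_Z$ and $y=\max[r_l]_{\delta,Z}$, and define $x',y'$ likewise. Write $GLr_l=Ge_l+G(Lr_l-e_l)$ and use \eqref{two} and \eqref{ext}. As long as $x\le1$, we find
\[x'\le C\eta+2\epsilon x+Cx^2,\qquad y'\le(3\epsilon\Lambda^2+Cx)\,y+C_\eta ,\]
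with $C\ge1$. If $8C^2\eta\le1$, the bound $x\le2C\eta$ is preserved, and it implies $y'\le y/2+C_\eta$.

Start with $v_l=\psi_l$, for which $y$ is finite because $\delta>0$. After finitely many steps $y\le3C_\eta$. Now let $\delta\to0$. By the Arzel\`a--Ascoli argument a subsequence of the resulting tuples converges uniformly on $Z$. The limits $v_l$ are Lipschitz, with $Lv_l=L\psi_l$ on $Z$ and $\|v_l-f_l\|_Z\le2C\eta$.

By the construction in \eqref{ext} with $\delta=0$, their components extend to Lipschitz functions of the $u_j$. A Lipschitz function agrees with a $C^1$-function outside a set of arbitrarily small measure \cite[3.1.16]{Fed}. By Lemmas~\ref{thin} and~\ref{lusin}, the $v_l$ therefore agree with $C^1$-elements of $X_T$ on a refinement of $Z$. For small $\eta$ we may use these in place of the $f_a$ in \eqref{hom}. Then $\sum v_aB_a$ is a gauge operator, and \eqref{good} follows.
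\end{proof}

\begin{theorem}\label{reg}
Let $u_1,\dots,u_d$ be $C^{n-1}$-submersions which satisfy the Assumption. There are arbitrarily small balls $V\subset U$ about $0$, depending only on the $u_j$, with the following property. Let $p_j,g$ be $C^1$ on $U$, and let $h_j:\R^{n-1}\to\R^{m_j}$ be Borel functions with
\begin{equation}\label{eq}
\sum_jp_j(z)\cdot h_j(u_j(z))=g(z)
\end{equation}
on a Borel set $Z\subset V$. Then for every $\eta>0$ there are $C^1$-functions $\tilde h_j$ which satisfy \eqref{eq} on a subset $Z'\subset Z$ with $|Z\setminus Z'|<\eta$.
\end{theorem}
\begin{proof}
Rescale the equation to normalize the $p_j$. By Lemma~\ref{lusin} we may assume that $Z$ is regular and that $(h_j\circ u_j)\in C_J(Z)$. Run through the closed sets $T$ in an order extending inclusion, and apply Lemmas~\ref{sweep}--\ref{gain} to each. For $T\ne J$ use Lemma~\ref{gain} with zero data. For $T=J$ use it with $\psi_0=(h_j\circ u_j)$. Only finitely many refinements occur.
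\end{proof}

\begin{remark}
The given solution need not be regular itself. For example, $h_1(x,y)-h_2(x,z)=0$ is solved by $h_1=h_2=c(x)$ for every function $c$. The gauge operators remove such terms.
\end{remark}

\section{Applications}\label{secappl}

Let $F\in C^\infty(\Omega)$ be a $C^{n-1}$-superposition in the form of Lemma~\ref{normal}. After shrinking $\Omega$, each component of each $\xi_i$ vanishes either identically or nowhere. Choose the origin so that the Assumption holds, and take $V\subset U\subset\Omega$ from Theorem~\ref{reg}.

We introduce variables $y_\beta$, $\beta\in\mathbb N_0^n$, in graded lexicographic order. For a polynomial $P$ in these variables, $P[F]$ denotes the result of substituting $\partial^\beta F$ for $y_\beta$. A \emph{relation over $\mathcal R_i$} is a nonzero $P\in\mathcal R_i[y]$ together with a Borel set $Z\subset V$ of positive measure, such that $P[F]=0$ on $Z$ and the coefficients occurring in $P$ have no zeros on $Z$. We eliminate the foliations one by one, using leaders and separants as in Ritt's differential algebra \cite{Rit}.

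\begin{lemma}\label{elim}
If there is a relation over $\mathcal R_i$, $i\ge1$, there is one over $\mathcal R_{i-1}$.
\end{lemma}
\begin{proof}
Choose a relation $(P,Z)$ whose largest variable $y_\gamma$ is minimal and, subject to this, whose degree in $y_\gamma$ is minimal. Write $P_\beta=\partial P/\partial y_\beta$. By minimality $P_\gamma[F]\ne0$ almost everywhere on $Z$. The coefficients of $P$ are polynomials over $\Q$ in $a\circ u_i$ and $b_j\circ u_j$, $j<i$, where $a=(a_1,\dots,a_r)$ and the $b_j$ are finite tuples of $C^1$-functions.

The gradient of the $C^1$-function $P[F]$ vanishes almost everywhere on $Z$. The field $\xi=\xi_i$ annihilates $a\circ u_i$. Hence, almost everywhere on $Z$,
\[\sum_{\beta,l}P_\beta[F]\,\xi^l\,\partial^{\beta+e_l}F+\sum_{j<i}\frac{\partial P}{\partial b_j}[F]\;(Db_j\circ u_j)\;du_j(\xi)=0 .\]
This is an equation of the form \eqref{eq}, with $C^1$-coefficients, solved by the continuous matrices $Db_j$. By Theorem~\ref{reg} we may replace these by $C^1$-matrices, on a smaller set $Z$ of positive measure.

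Let $e_l$ be the largest unit multi-index with $\xi^l\not\equiv0$. We have found a polynomial
\[P^{(1)}=\xi^lP_\gamma\,y_{\gamma+e_l}+(\text{terms in smaller variables})\]
with coefficients in $\mathcal R_{i-1}[a\circ u_i]$ and $P^{(1)}[F]=0$ on $Z$. \emph{No new function of $u_i$ has appeared.} Repeating this step gives, for $1\le s\le r$, polynomials over the same ring,
\[P^{(s)}=(\xi^l)^sP_\gamma\,y_{\gamma+se_l}+(\text{terms in smaller variables}),\]
all vanishing at $F$ on one set $Z$ of positive measure.

Choose an ultrafilter in the measure algebra of $Z$. The measurable functions, modulo those vanishing on a member of it, form a field. Let $\mathbb K$ be the subfield generated by $\mathcal R_{i-1}$. Each of the $r+1$ elements $\partial^{\gamma+se_l}F$, $0\le s\le r$, is algebraic over the field generated by $\mathbb K$, $a\circ u_i$ and the smaller derivatives of $F$. Let $M$ be the number of multi-indices $\beta\le\gamma+re_l$. The corresponding derivatives generate a field of transcendence degree at most $M+r-(r+1)<M$ over $\mathbb K$. So they are algebraically dependent over $\mathbb K$. Clearing denominators gives a relation over $\mathcal R_{i-1}$ on a member of the ultrafilter.
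\end{proof}

\begin{theorem}\label{pde}
Let $n\ge3$ and let $F\in C^\infty(\Omega)$ be a $C^{n-1}$-superposition. Then there is a nonzero $P\in\Q[y]$ with $P[F]=0$ on a set of positive measure. If $F$ is analytic and $\Omega$ is connected, then $P[F]=0$ on $\Omega$.
\end{theorem}
\begin{proof}
Since $F\in\mathcal R_d$, either $y_0-F$ or $y_0$ gives a relation over $\mathcal R_d$. Apply Lemma~\ref{elim} $d$ times and note that $\mathcal R_0=\Q$. The last assertion is the identity theorem.
\end{proof}

\begin{theorem}\label{main}
For every $n\ge3$, the function of Example~\ref{ex} is on no nonempty open subset of $\R^n$ a finite superposition of $C^{n-1}$-functions of fewer than $n$ variables. The same holds for all real entire functions outside a set of first category.
\end{theorem}
\begin{proof}
Functions of fewer variables can be regarded as functions of $n-1$ variables. If an entire function $F$ is such a superposition on some open set, then $P[F]=0$ on $\R^n$ for a nonzero $P\in\Q[y]$, by Theorem~\ref{pde} and analytic continuation. In particular $P[F](0)=0$, which is impossible in Example~\ref{ex}. For each of the countably many $P$, this condition defines a closed nowhere dense set of entire functions.
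\end{proof}

\begin{remark}
The hypothesis $C^{n-1}$ serves to form brackets of length $n-1$ in Lemmas~\ref{charts} and~\ref{mix}. Everything else needs only $C^2$. We make no claim for $k<n-1$. Nor does the method apply to the root of the equation of degree seven, which does satisfy algebraic differential equations.
\end{remark}

\appendix
\section{Chains of leaves}

The arguments below are versions, for finite smoothness, of Sussmann's orbit theorem \cite{Sus} and of the absolute continuity of iterated flows in \cite{CNSW}. Both use the formula
\begin{equation}\label{br}
\partial_{t_1}\cdots\partial_{t_{m-1}}\big|_{t=0}(e^{t_1W_1})^*\cdots(e^{t_{m-1}W_{m-1}})^*W_m=[W_1,[W_2,\dots,W_m]],
\end{equation}
valid for $m\le n-1$ and vector fields with $C^{n-1}$-flows.

\begin{proof}[Proof of Lemma~\ref{charts}]
If $D_S^1$ has rank $1$, take $w_S=u_j$ for some $j\in S$. If $D_S$ has rank $n$, take $r_S=\mathrm{id}$. Otherwise the ranks of $D^1_S\subset\dots\subset D^{n-1}_S$ lie between $2$ and $n-1$, so $D^r_S=D_S^{r+1}$ for some $r\le n-2$. This distribution has a $C^1$-frame and is stable under brackets with the $Y_j$, $j\in S$. Hence it equals $D_S$. It is invariant under the flows of these $Y_j$, since the pulled-back frame solves a linear differential equation.

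By \eqref{br}, pullbacks of the $Y_j$ under compositions of these flows span $D_S(0)$. Choose a basis $W_1,\dots,W_m$ among them. These fields are tangent to $D_S$, and their flows are $C^{n-1}$ and preserve $D_S$. For $t$ in a linear complement of $D_S(0)$, the map $(t,r)\mapsto e^{r_1W_1}\cdots e^{r_mW_m}(t)$ is the inverse of the required chart.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{mix}]
(1) Fix $z$ and all $y_i$ except one belonging to the letter $T$. The remaining variable is mapped to $r_T(z_q)-r_T(z)$ by a $C^2$-diffeomorphism onto its image, with Jacobian bounded away from zero. Change variables and integrate out the other $y_i$.

(2) First let $|\alpha|\le N^{n+1}$. We claim that, if $V$ is small, the map $y\mapsto r_T(z_q)$ is a submersion at almost every $y$, for every $z$.

Divide the $N$ blocks of $\alpha$ into $n$ consecutive stretches of $n2^{2^d}$ blocks. Each stretch contains $n-1$ blocks with the same set of letters. The brackets of length at most $n-1$ of the coordinate fields $\partial/\partial r_S$ of these letters span $D_T$, because the letters generate $T$.

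Let $\Psi(z',t)$ be the endpoint of the stretch started at $z'$. For a unit covector $\zeta$ on $D_T(z')$ consider the $C^{n-2}$-functions
\[t\mapsto\zeta\bigl((D_{z'}\Psi)^{-1}\partial_{t_i}\Psi\bigr).\]
By \eqref{br}, one of them has a nonzero derivative of order at most $n-2$ at $t=0$. By compactness this remains true at all small $t$, uniformly in $z'$, $\zeta$ and the finitely many words in question. This determines the size of $V$. At almost every zero of a $C^{n-2}$-function all its derivatives up to that order vanish. So the common zeros of our functions form a null set.

If the variables of the earlier stretches span a proper subspace of $D_T(z')$, choose $\zeta$ to annihilate it. Then the rank increases for almost every $t$. Since there are $n$ stretches, the claim follows from Fubini's theorem.

The critical points in the support of the kernel form a compact set with null sections over each $z$. Cutting off a small neighborhood of this set therefore costs arbitrarily little mass, uniformly in $z$. On the rest, use a partition of unity, take $r_T(z_q)-r_T(z)$ as part of a $C^2$-coordinate system, and integrate out the other coordinates. This gives a $C^1$-kernel for the word $(T)$. The same operation contracts an $S$-mixing factor of length at most $N^{n+1}$ inside a longer word, since the rest of the chain depends only on the endpoint of that factor.

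Now let $\alpha$ be arbitrary. A word of length $N^m$, whose letters generate a set with leaves of dimension at most $m$, has a factor which is $S$-mixing for some $S$. Indeed, cut it into $N$ equal parts. Either all parts generate the same set as the whole, or one generates a set of smaller leaf dimension and induction on $m$ applies. Contracting such factors repeatedly, we shorten each of the $N$ blocks of $\alpha$ to length less than $N^n$ without changing the set it generates. This reduces (2) to the case already treated.

(3) Apply (2) on a slightly larger ball, to a nonnegative kernel equal to $1$ on all chains in $V$, and extend $f$ by zero.
\end{proof}

\end{document}
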